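# Beyond the greedy bound for domination and set cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for large $\delta$, every $n$-vertex graph of minimum degree $\delta$ has a dominating set of size at most $(\ln\delta-c\ln\ln\delta)\,n/\delta$, where $c>0$ is an absolute constant. This is best possible up to the value of $c$. It determines the order of the second term in the extremal problem of Arnautov and Payan. For arbitrary set systems with sets of size at most $k$, we improve the classical bound $\ln k+O(1)$ on the ratio of integral to fractional covers to $\ln k-(\frac13-o(1))\ln\ln\ln k$.

## 1. Introduction

### Domination

Let $\gamma(G)$ be the domination number of a graph $G$. Let $\gamma_t(G)\ge\gamma(G)$ be its total domination number, the least size of a set containing a neighbour of every vertex. Put
$$c_\delta=\sup\{\gamma(G)/|V(G)| : G\text{ has minimum degree at least }\delta\}.$$

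Arnautov and Payan [2] proved that $c_\delta\le H_{\delta+1}/(\delta+1)$, where $H_k$ is the harmonic number. Alon [1] showed that the leading term $\ln\delta/\delta$ is correct. Random graphs give $c_\delta\ge(\ln\delta-2\ln\ln\delta-O(1))/\delta$; see [10] and Section 2.6.

The upper bound was refined by Clark et al. and by Biró et al. [8]. Bujtás and Klavžar [6] improved it for $5\le\delta\le50$ and asked how good such bounds are. Later work gives $c_5\le1/3$, $c_6\le127/418$ and $c_7\le2/7$; see the table in [12]. To my knowledge, every previous general upper bound is at least $(\ln\delta-O(1))/\delta$. We show that random graphs, and not the greedy bound, give the correct order of the second term.

**Theorem 1.** For all sufficiently large $\delta$, every $n$-vertex graph $G$ of minimum degree at least $\delta$ satisfies
$$\gamma(G)\le\gamma_t(G)\le\frac n\delta\left(\ln\delta-10^{-6}\ln\ln\delta\right).$$
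Consequently,
$$c_\delta=\frac{\ln\delta-\Theta(\ln\ln\delta)}{\delta}.$$

### Set cover

A *fractional cover* of a finite set system assigns weights $x_S\ge0$ to its sets so that $\sum_{S\ni v}x_S\ge1$ for every element $v$. If all sets have size at most $k$, the greedy algorithm finds a cover costing at most $H_k$ times the fractional optimum. This is due to Johnson, Stein and Lovász, and to Chvátal for arbitrary costs [13].

The best previous improvements that I know of save at most a constant:

- For unit costs, the integrality gap is at most $H_k-1/6$ (Fujito and Okumura; see [4], which also settles $k=3$).
- For unit costs, the best approximation ratio is about $H_k-0.6402$ for large $k$ [9].
- For arbitrary costs, the best approximation ratio is $H_k-\Omega(\log^2k/k)$ [11].

In the other direction, the integrality gap can be $\ln k-O(\ln\ln k)$ (de A. Moreira and Kohayakawa; see [4]), and approximation within $\ln k-O(\ln\ln k)$ is hard [15]. Gupta, Lee and Li [11] ask where the truth lies. We obtain an unbounded saving.

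**Theorem 2.** There is a function
$$\rho_k=\ln k-\tfrac13\ln\ln\ln k+O(\ln\ln\ln\ln k)\qquad(k\to\infty)$$
with the following property. For every fractional cover $x$ by sets of size at most $k$, there is a random cover containing each set $S$ with probability at most $\rho_kx_S$. Thus weighted $k$-set cover has integrality gap at most $\rho_k$. It also has a randomized polynomial-time algorithm with expected approximation ratio $\rho_k$.

The two proofs are independent. Theorem 1 gives the larger saving because it uses the symmetry of adjacency. Both results are asymptotic, and they do not improve the numerical bounds for small $\delta$ or $k$.

## 2. Proof of Theorem 1

### 2.1. Set-up

Write $\Gamma(v)$ for the open neighbourhood of $v$. For a function $p$ on the vertex set $V$, write $p(X)=\sum_{v\in X}p(v)$. A set *covers* $X$ if it contains a neighbour of every vertex of $X$. Entropy $H$ is taken with natural logarithms. Put
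$$L=\ln\delta,\qquad g=10^{-6}\ln L,\qquad K=L^{0.001}=e^{1000g},\qquad W=L^{1/3},$$
$$t=L-W,\qquad \eta=8g/W,\qquad \lambda=L^{-0.7},\qquad N=n/\delta,\qquad u=Ne^W=ne^{-t}.$$
Throughout, $\delta$ is sufficiently large. The minimum degree condition gives, for every probability measure $p$ on $V$,
$$\frac1n\sum_v N\,p(\Gamma(v))\ge1.\tag{1}$$

Suppose for a contradiction that $\gamma_t(G)>N(L-g)$. Replacing $G$ by many disjoint copies, we may take $n$ as large as we wish.

Let $\omega$ be a random multiset of vertices with independent Poisson multiplicities of mean $t/\delta$. Let $U=U(\omega)$ be the set of vertices with no neighbour in $\omega$. Then $\Pr(v\in U)=e^{-t\deg(v)/\delta}\le e^{-t}$. By the law of large numbers over the copies, the event
$$\mathcal E=\{N(t-1)\le|\omega|\le N(t+1),\ \ |U|\le2u\}$$
has probability at least $1/2$. Write $\mathbb E_*$ for expectation conditional on $\mathcal E$. Thus $\mathbb E_*X\le2\,\mathbb EX$ whenever $X\ge0$. Our assumption implies:
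$$\text{on }\mathcal E,\text{ no set of at most }N(W-g-1)\text{ vertices covers }U.\tag{2}$$

The plan is to deduce from (2) that $U$ carries a probability measure giving nearly equal mass to most neighbourhoods. We then draw a sample from this measure. The near-equality forces the sample to have almost maximal entropy. On the other hand, (2) forces much of the sample to be sparse, and we show that sparse samples have short descriptions.

### 2.2. Containers

Call a set *$r$-sparse* if every vertex of $G$ has at most $r$ neighbours in it. Let $d_r(X)$ be the least number of vertices whose deletion makes $X$ $r$-sparse. This function is increasing in $X$. Let $X_\pi$ contain each vertex of $X$ independently with probability $\pi$. Call $X$ *$(r,\pi,\theta)$-tame* if
$$\mathbb E\,d_r(X_\pi)\le\theta\pi|X|.$$

The following lemma belongs to the container method [3]. It is a variant of Theorem B of Campos and Samotij [7], and the proof follows their idea.

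**Lemma 3.** Let $X\subseteq V$, $0<\pi\le1/2$ and $0<\theta<1$. One can assign an $(r,\pi,\theta)$-tame set $C(F)\subseteq X$ to each $r$-sparse $F\subseteq X$ so that the following holds. Every $r$-sparse $I\subseteq X$ has a subset $F$ with $|F|\le2\pi|X|/\theta$ and $I\subseteq C(F)$.

We call $F$ a *fingerprint* of $I$, and $C(F)$ a *container*.

*Proof.* Let $P(F)$ be the probability that $F\cup X_\pi$ is $r$-sparse. For $r$-sparse $F$ we have $P(F)\ge(1-\pi)^{|X|}\ge e^{-2\pi|X|}$. Define
$$C(F)=\{v\in X:P(F\cup\{v\})\ge(1-\theta)P(F)\}.$$
Starting from $F=\emptyset$, add vertices of $I\setminus C(F)$ one at a time for as long as possible. Each addition multiplies $P(F)$ by less than $e^{-\theta}$. Hence there are at most $2\pi|X|/\theta$ additions.

To prove tameness, let $Z$ have the law of $X_\pi$ conditioned on $F\cup X_\pi$ being $r$-sparse. For $v\in C(F)$,
$$\Pr(v\in Z)=\pi P(F\cup\{v\})/P(F)\ge(1-\theta)\pi.$$
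The conditioning event is decreasing. So when $Z$ is exposed vertex by vertex, each conditional inclusion probability is at most $\pi$. We can therefore couple $Z\subseteq X_\pi$. The set $Z$ is $r$-sparse, and $\mathbb E|(X_\pi\cap C(F))\setminus Z|\le\theta\pi|C(F)|$. ∎

### 2.3. A measure on the uncovered vertices

Put $r=2K^3$ and $\pi_1=2K\lambda e^{-W}$.

**Lemma 4.** For every $\omega\in\mathcal E$ there are a probability measure $p$ on $U$ and a set $Y\subseteq U$ such that:

- (a) $p(\Gamma(v))\le(1+\eta)/N$ for every vertex $v$;
- (b) $H(p)\ge\ln u-7g$;
- (c) $p(\{v:p(v)>K/u\})\le0.01$;
- (d) $p(Y)\ge0.99$, and $Y$ is $(r,\pi_1,K^{-2})$-tame.

*Proof.* Repeatedly remove from $U$ a $(K,\pi_1,K^{-2})$-tame set of size at least $u/K^2$, for as long as one exists. Let $Y$ be the union of the removed sets, and let $U'=U\setminus Y$. At most $2K^2$ sets are removed, and a union of that many $K$-sparse sets is $r$-sparse. So $Y$ is $(r,\pi_1,K^{-2})$-tame.

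Put $T=W-3g$. Let $w=e^{3g}$ on $Y$ and $w=e^{3g}/K$ on $U'$. For $z:V\to[0,\infty)$ with $z(V)=NT$, define
$$\Psi(z)=\sum_{v\in U}w(v)e^{-z(\Gamma(v))}.$$

**Claim.** $\Psi(z)>N$ for every such $z$.

Suppose that $\Psi(z)\le N$. Put $z'(v)=(z(v)+T/\delta)/2$ and $q(v)=e^{-z'(\Gamma(v))}$. Then $z'(V)=NT$ and $q(v)^2\le e^{-z(\Gamma(v))}e^{-T}$. By Cauchy–Schwarz,
$$q(Y)\le N\sqrt{|Y|/u}\le2N,\qquad q(X)\le N\sqrt{K|X|/u}\quad\text{for }X\subseteq U'.\tag{3}$$

Draw $\lceil NT\rceil$ independent vertices from the distribution $z'/(NT)$. Let $U''$ be the part of $U$ that they fail to cover. Then $\Pr(v\in U'')\le q(v)$. By (3) and Markov's inequality, with probability at least $1/2$,
$$|U''\cap Y|\le6N\quad\text{and}\quad|U''\cap U'|\le KN.\tag{4}$$

Apply Lemma 3 to $U'$ with parameters $(K,\pi_1,K^{-2})$. The fingerprints have size at most $f=8K^3\lambda N$. So at most $(2eu/f)^f\le e^{2Wf}$ containers are needed. By the choice of $U'$, every container $C$ has size less than $u/K^2$. Hence $q(C)\le N$ by (3).

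Let $s_C$ be the largest size of a $K$-sparse subset of $C\cap U''$. Then $\mathbb Es_C\le N$. One vertex covers at most $K$ members of a $K$-sparse set, so changing one draw changes $s_C$ by at most $K$. The bounded differences inequality [14] gives
$$\Pr(s_C\ge2N)\le\exp\left(-\frac{2N^2}{\lceil NT\rceil K^2}\right)\le\exp\left(-\frac N{WK^2}\right).$$
Since $32K^5\lambda W^2\le1$, we have $2Wf\le N/(2WK^2)$. As $N$ is large, a union bound gives an outcome satisfying (4) in which every $K$-sparse subset of $U''\cap U'$ has size below $2N$.

Now repeatedly choose a vertex with more than $K$ uncovered neighbours in $U''\cap U'$. After at most $N$ choices, the uncovered part of $U''\cap U'$ is $K$-sparse. Cover this part and $U''\cap Y$ one vertex at a time. In total we have covered $U$ with at most
$$\lceil NT\rceil+N+2N+6N\le N(W-g-1)$$
vertices. This contradicts (2) and proves the claim.

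Choose $z$ minimizing $\Psi$, and put $p(v)=w(v)e^{-z(\Gamma(v))}/\Psi(z)$ for $v\in U$. Let $M=N\max_vp(\Gamma(v))$. By (1), $M\ge1$. Since $\partial\Psi/\partial z(v)=-\Psi(z)\,p(\Gamma(v))$, the minimizer $z$ is supported on vertices attaining this maximum. Therefore
$$\sum_vp(v)z(\Gamma(v))=\sum_vz(v)p(\Gamma(v))=TM.$$
By the claim and the definition of $p$,
$$\ln N<\ln\Psi(z)=H(p)+3g-p(U')\ln K-TM.$$
Rearranging,
$$\big(\ln(2u)-H(p)\big)+p(U')\ln K+T(M-1)<6g+\ln2\le7g.$$
All three terms on the left are nonnegative. This gives (a), (b) and (d). Finally, $x\ln x\ge-1$ and $|U|\le2u$ imply
$$7g\ge\sum_{v\in U}p(v)\ln(2u\,p(v))\ge p(\{v:p(v)>K/u\})\ln K-1,$$
which gives (c). ∎

Fix such $p$ and $Y$ for each $\omega\in\mathcal E$. Let $p^\circ$ be the restriction of $p$ to the vertices with $p(v)\le K/u$. For any set $X$, possibly depending on $\omega$,
$$\mathbb E_*\,p^\circ(X)\le\frac{2K}u\,\mathbb E|X\cap U|.\tag{5}$$
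Also, by (a), every vertex $x$ satisfies
$$\sum_vp(v)\,|\Gamma(v)\cap\Gamma(x)|=\sum_{x'\in\Gamma(x)}p(\Gamma(x'))\le\frac{2\deg x}N.\tag{6}$$

### 2.4. The structure of the graph

Put $y=L^{-0.8}$ and $b=L^{0.02}$. Call two vertices, possibly equal, *close* if they have at least $y\delta$ common neighbours.

**Lemma 5.** There is a fixed set $V_0$ of vertices of degree at most $2\delta$ such that $\mathbb E_*p^\circ(V_0)\ge0.98$, and each vertex of $V_0$ is close to fewer than $\delta e^{-b}$ vertices of $V_0$.

*Proof.* Put $h=\lceil L^{0.1}\rceil$ and $s=t/h$. Write $\omega$ as a sum of independent multisets $\omega_1,\dots,\omega_h$, each with Poisson multiplicities of mean $s/\delta$. Inequality (5) also holds for sets depending on these multisets. Define
$$Z_i(v)=\frac{e^s}{\delta^2}\sum_{x\in U(\omega_i\setminus\Gamma(v))}|\Gamma(v)\cap\Gamma(x)|.$$
Call $v$ *quiet* if $\deg v\le2\delta$ and $\Pr(Z_1(v)\le K)\ge K^{-2}$.

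*Step 1: vertices that are not quiet carry little mass.* By (5), the vertices of degree above $2\delta$ have expected $p^\circ$-mass at most $2Ke^{-t}$.

If $v\in U$, then $\omega_1\setminus\Gamma(v)=\omega_1$. So (6) gives
$$\sum_vp(v)Z_1(v)\le\frac{2e^s}{\delta^2N}\sum_{x\in U(\omega_1)}\deg x.$$
The right side has expectation at most $2$, because $de^{-sd/\delta}\le\delta e^{-s}$ for $d\ge\delta$. Hence $\mathbb E_*p(\{v:Z_1(v)>K\})\le4/K$.

The variable $Z_1(v)$ is independent of the event $v\in U$. So by (5), the non-quiet vertices with degree at most $2\delta$ and $Z_1(v)\le K$ have expected $p^\circ$-mass at most $2/K$. Altogether, non-quiet vertices have expected $p^\circ$-mass at most $7/K$.

*Step 2: the vertices close to one quiet vertex carry very little mass.* Let $v$ be quiet, and let $C$ be a fixed set of vertices close to $v$. By (6), we always have $p(C)\le4/(yN)$. The probability that $Z_i(v)>K$ for every $i$ is at most $e^{-h/K^2}$.

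Now condition on a value of $\omega_i\setminus\Gamma(v)$ for which $Z_i(v)\le K$. At most $K\delta e^{-s}/y$ vertices of $C$ are left uncovered by this multiset. Each of them has at least $y\delta$ neighbours in $\Gamma(v)$. It therefore escapes the rest of $\omega_i$ with probability at most $e^{-ys}$. Independently, it escapes the other $h-1$ multisets with probability at most $e^{-(t-s)}$. Summing over $i$ and using (5),
$$\mathbb E_*p^\circ(C)\le\frac{8e^{-h/K^2}+2hK^2e^{-ys}}{yN}\le\frac{e^{-2b}}N.$$
Here we used $h/K^2\ge L^{0.098}$ and $ys\ge L^{0.1}/2$.

*Step 3.* Start with the set of quiet vertices. While some member is close to at least $\delta e^{-b}$ members, delete all the members close to it. There are at most $Ne^b$ rounds. By Step 2, they remove expected $p^\circ$-mass at most $e^{-b}$. Let $V_0$ be the remaining set. By (c), its expected $p^\circ$-mass is at least $0.99-7/K-e^{-b}\ge0.98$. ∎

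Let $V_1$ consist of the vertices of $V_0$ with at least $\delta/(8K)$ neighbours in $V_0$. The next two lemmas use the symmetry of adjacency in an essential way.

**Lemma 6.** $\mathbb E_*p^\circ(V_1)\ge0.88$.

*Proof.* Let $\bar p=\mathbb E_*p$. Let $\mu$ be the restriction of $\mathbb E_*p^\circ$ to $V_0$, and let $\nu=\bar p-\mu\ge0$. Then $\nu(V)\le0.02$, and $\mu(v)\le2K/n$ by (5).

The numbers $N\bar p(\Gamma(v))$ are at most $1+\eta$ and have average at least $1$. So at most $2\eta n$ of them are below $1/2$. The corresponding vertices have $\mu$-mass at most $4K\eta\le0.01$.

Every $v\in V_0\setminus V_1$ has $\mu(\Gamma(v))\le1/(4N)$. If also $N\bar p(\Gamma(v))\ge1/2$, then $\nu(\Gamma(v))\ge1/(4N)$. Such vertices have $\mu$-mass at most
$$4N\sum_v\mu(v)\nu(\Gamma(v))=4N\sum_v\nu(v)\mu(\Gamma(v))\le0.08(1+\eta)\le0.09.$$
Thus $\mu(V_1)\ge0.98-0.01-0.09$. ∎

Put $\pi_2=L^{-0.75}/\delta$.

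**Lemma 7.** Every $(r,\pi_2,K^{-12})$-tame subset of $V_1$ has fewer than $n/K$ vertices.

*Proof.* Let $C\subseteq V_1$ with $|C|\ge n/K$. Write $\pi=\pi_2$, $d=\lceil\delta/(16K^2)\rceil$ and $\rho=\lfloor r\rfloor+1$. Let $R$ be the set of vertices of $V_0$ with at least $d$ neighbours in $C$. There are at least $n\delta/(8K^2)$ adjacent pairs in $C\times V_0$, and degrees in $V_0$ are at most $2\delta$. Hence $|R|\ge n/(32K^2)$.

For each $x\in R$, fix a $d$-subset $\Gamma_x$ of $\Gamma(x)\cap C$. Choose $x\in R$ uniformly, and then choose a uniform $\rho$-subset $A$ of $\Gamma_x$. Let $(x',A')$ be an independent copy, and set
$$\Sigma=\mathbb E\left[|A\cap A'|\,\pi^{-|A\cap A'|}\right].$$

We first show that $\mathbb E\,d_r(C_\pi)\ge1/\Sigma$. Given $C_\pi$, put $X_v=\pi^{-\rho}\Pr_A(v\in A\subseteq C_\pi)$. Any set whose deletion makes $C_\pi$ $r$-sparse meets every possible $A\subseteq C_\pi$. Hence
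$$\pi^{-\rho}\Pr_A(A\subseteq C_\pi)\le d_r(C_\pi)^{1/2}\Big(\sum_vX_v^2\Big)^{1/2}.$$
The left side has expectation $1$, and $\mathbb E\sum_vX_v^2=\Sigma$. Cauchy–Schwarz gives the assertion.

To bound $\Sigma$, fix $x,x'$ and put $a=|\Gamma_x\cap\Gamma_{x'}|$ and $\xi=a\rho^2/(d^2\pi)$. We have $\Pr(|A\cap A'|\ge j)\le\binom aj(\rho/d)^{2j}$. So the conditional contribution to $\Sigma$ is at most
$$\sum_{j=1}^\rho\frac{\xi^j}{(j-1)!}.\tag{7}$$

If $x,x'$ are not close, then $\xi=O(K^{10}L^{-0.05})\le1$, and (7) is at most $3\xi$. Degrees in $C$ are at most $2\delta$, so $\mathbb Ea\le2\delta d/|R|$. These pairs therefore contribute $O(K^{10}/(\pi n))$ to $\Sigma$.

For close pairs, $a\le d$ gives $\xi\le L$, so (7) is at most $3L^\rho$. By Lemma 5, the probability that $x,x'$ are close is at most $\delta e^{-b}/|R|\le32K^2e^{-b}/N$. Since $\rho\ln L=o(b)$, these pairs contribute at most $1/N\le1/(\pi n)$.

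Thus $\mathbb E\,d_r(C_\pi)\ge\pi n/K^{11}$, and $C$ is not tame. ∎

### 2.5. The entropy contradiction

Sample $\omega$ conditionally on $\mathcal E$. Put $m=\lfloor\lambda N\rfloor$. Given $\omega$, let $Q=(Q_1,\dots,Q_m)$ consist of independent samples from $p$. We bound the unconditional entropy $H(Q)$ in two ways.

**Lower bound.** By (b), $H(Q\mid\omega)\ge m(\ln n-t-7g)$.

Let $\varphi(Q)$ be the fraction of vertices with no neighbour in $Q$. Since $Q$ lies in $U$, the multiset $\omega$ is supported on these $\varphi(Q)n$ vertices. Before conditioning on $\mathcal E$, and given its size, $\omega$ consists of independent uniform vertices. So, conditionally on $\mathcal E$, it is supported on a specified set of $\varphi n$ vertices with probability at most $2\varphi^{N(t-1)}$.

A distribution supported on an event of reference probability $q$ has relative entropy at least $\ln(1/q)$. Apply this to the law of $\omega$ given $Q$, and use Jensen's inequality. The mutual information satisfies
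$$I(\omega;Q)\ge-N(t-1)\ln\mathbb E_*\varphi(Q)-\ln2.$$

Put $\lambda'=m/N$. For each $\omega$, the numbers $a_v=Np(\Gamma(v))$ lie in $[0,1+\eta]$ and have average at least $1$. By convexity,
$$\mathbb E[\varphi(Q)\mid\omega]\le\frac1n\sum_ve^{-\lambda'a_v}\le1-\frac{1-e^{-\lambda'(1+\eta)}}{1+\eta}=1-\int_0^{\lambda'}e^{-(1+\eta)x}\,dx.$$
The last expression is at most $e^{-\lambda'}+\eta\lambda'^2/2\le e^{-\lambda'+\eta\lambda'^2}$. Since $\eta\lambda L=8gL^{-1/30}\le1$,
$$I(\omega;Q)\ge m(t-1)(1-\eta\lambda)-\ln2\ge m(t-3).$$
Therefore
$$H(Q)=H(Q\mid\omega)+I(\omega;Q)\ge m(\ln n-7g-3).\tag{8}$$

**Upper bound.** Let $S(Q)$ be a largest $r$-sparse subset of $V_1\cap\{Q_1,\dots,Q_m\}$, chosen by a fixed rule. We claim that $\mathbb E_*|S(Q)|\ge m/2$.

Let $Y^\circ=\{v\in Y\cap V_1:p(v)\le K/u\}$. By (d) and Lemma 6, $\mathbb E_*p(Y^\circ)\ge0.87$. Let $B=Y^\circ\cap\{Q_1,\dots,Q_m\}$. The expected number of pairs $i<j$ with $Q_i=Q_j\in Y^\circ$ is at most $m^2K/u\le0.01m$. So $\mathbb E_*|B|\ge0.86m$.

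Fix $\omega$ and extend $Q$ to an infinite sequence of independent samples. Let $m'$ be an independent Poisson variable of mean $2\lambda N$. The vertices of $Y^\circ$ occur among the first $m'$ samples independently, each with probability at most $2\lambda NK/u=\pi_1$. Also $\Pr(m'\ge m)\ge1/2$. Hence the tameness of $Y$ gives
$$\mathbb E[d_r(B)\mid\omega]\le2\,\mathbb E\,d_r(Y_{\pi_1})\le8\lambda N/K\le0.01m.$$
Since $|S(Q)|\ge|B|-d_r(B)$, the claim follows.

Apply Lemma 3 to $V_1$ with parameters $(r,\pi_2,K^{-12})$. The set $S(Q)$ has a fingerprint $F$ of size at most $2K^{12}\pi_2n\le m/4$. By Lemma 7, $|C(F)|<n/K$.

Give each position of $Q$ one of three labels. The first marks the first occurrences of the vertices of $F$. The second marks the first occurrences of the vertices of $S(Q)\setminus F$. The third marks all other positions.

The entries with the first label determine $C(F)$, which contains all entries with the second label. So a labelling in which the second label appears $j$ times arises from at most $n^mK^{-j}$ sequences. Since $\mathbb E_*j\ge m/4$,
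$$H(Q)\le m\ln3+m\ln n-\frac m4\ln K=m(\ln n+\ln3-250g).$$
This contradicts (8) and proves the upper bound in Theorem 1.

### 2.6. The lower bound

We include the standard argument. Take the binomial random graph with $n=\delta^2$ vertices and edge probability $q=(\delta+\delta^{2/3})/n$. By Chernoff's inequality, its minimum degree is at least $\delta$ with probability $1-o(1)$.

Let $j=\lfloor\delta(L-2\ln L-1)\rfloor$. Then $(1-q)^j=(e+o(1))L^2/\delta$. So a fixed $j$-set is dominating with probability at most $\exp(-2\delta L^2)$. There are at most $\exp(\delta L^2)$ such sets. Thus
$$c_\delta\ge\frac{\ln\delta-2\ln\ln\delta-1}{\delta},$$
which completes the proof of Theorem 1. ∎

## 3. Proof of Theorem 2

The notation of this section is independent of Section 2. We stop the usual random covering process early and then round a much cheaper fractional cover of most of the remainder. Rounding by random clocks is standard (see [5, 11]). The logarithmic potential below comes from Johnson's analysis of the greedy algorithm [13].

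### 3.1. Set-up

We may assume that $\sum_{S\ni v}x_S=1$ for every element $v$. Indeed, call this sum $c_v$. Replace each $S$ by its subsets $\{v\in S:\theta\le1/c_v\}$ for $\theta\in(0,1]$, and divide $x_S$ among them according to the measure of $\theta$. Repeated sets are allowed.

Write $x(v,f)=\sum_{S\ni v,f}x_S$. For large $k$, put
$$L=\ln k,\qquad g=\tfrac13\ln\ln L-4\ln\ln\ln L,\qquad s=L-g,\qquad D=e^g,$$
$$R=g^2D,\qquad b=g^2R,\qquad B=e^b,\qquad J=\lceil gR^2\rceil.$$
Then $bJ=O(g^9D^3)=o(\ln L)$, so $B^{3J}\le s$.

Give each set $T$ an independent Poisson clock of rate $x_T$. An element is covered when a set containing it rings. Let $U_t$ be the set of elements uncovered at time $t$, so that $\Pr(v\in U_t)=e^{-t}$. The *drift* of a process is its conditional expected rate of change.

Independently choose $j$ uniformly from $\{1,\dots,J\}$, and put
$$W=B^{3(j-1)},\qquad\varepsilon=B^{-3j},\qquad t_0=s-W.$$
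Thus $\varepsilon W=B^{-3}$. Call an ordered pair $(v,f)$ *heavy* if $x(v,f)>\varepsilon$. This includes all pairs $(v,v)$.

Fix a set $S$. Let $\kappa_t$ be the average of $x(v,f)$ over ordered pairs in $S\cap U_t$, and let $h_t$ be the fraction of these pairs that are heavy. Both are zero if $S\cap U_t=\emptyset$. Put
$$K_S=\mathbb E\int_0^s\kappa_t\,dt,\qquad\tau_S=\int_0^s\Pr(S\cap U_t\ne\emptyset)\,dt.$$

**Lemma 8.** We have $\tau_S\le\min\{L-g,\ L+2-K_S/2\}$ and $\mathbb Eh_{t_0}\le11K_S/J$.

*Proof.* Suppose that $S\cap U_t\ne\emptyset$, and let $a_T$ be the fraction of this set that lies in $T$. Then $\sum_Tx_Ta_T=1$ and $\sum_Tx_Ta_T^2=\kappa_t$.

Put $\psi(0)=0$ and $\psi(i)=2+\ln i$ for $i\ge1$. A ring of $T$ decreases $\psi(|S\cap U_t|)$ by at least $a_T+a_T^2/2$. Hence $\tau_S+K_S/2\le L+2$. Also $\tau_S\le s$.

Now fix $j$. Let $h^T$ be the fraction of ordered pairs in $S\cap U_t$ that are heavy and have their first element in $T$. A ring of $T$ increases $h_t$ by at most
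$$2a_Th_t-2h^T+9a_T^2.$$
For $a_T\le1/2$, this holds because the heavy pairs avoiding $T$ form a fraction at most $\min\{h_t,\ h_t-2h^T+a_T^2\}$ of all pairs, and $(1-a_T)^{-2}\le1+2a_T+8a_T^2$. For $a_T>1/2$, the displayed expression exceeds $1$, since $h^T\le a_T$.

As $\sum_Tx_Th^T=h_t$, the drift of $h_t$ is at most $9\kappa_t$. Also $h_t\le\kappa_t/\varepsilon$. Let $K_{S,j}$ be the contribution to $K_S$ of the interval $[s-B^{3j},t_0]$. For every $t$ in this interval,
$$\mathbb E[h_{t_0}\mid j]\le B^{3j}\,\mathbb E\kappa_t+9K_{S,j}.$$
Averaging over $t$ gives the bound $11K_{S,j}$. The $J$ intervals have disjoint interiors, so averaging over $j$ finishes the proof. ∎

**Proposition 9.** There are random variables $z_S\ge0$, determined by $j$ and the process up to time $s$, such that:

- (i) $\mathbb Ez_S\le O(1/g)+11K_S/g^2$ for every set $S$;
- (ii) $\Pr\big(\sum_{S\ni v}x_Sz_S<1/2\ \big|\ v\in U_s\big)\le1/D$ for every element $v$.

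*Deduction of Theorem 2.* Build a cover in three steps.

1. Take each set that rings by time $s$ and covers a new element when it rings.
2. Take each set $S$ independently with probability $\min\{1,2gx_Sz_S\}$.
3. For each element still uncovered, take one set containing it, chosen with probabilities $x_S$.

Step 1 takes $S$ with probability $x_S\tau_S$. By (ii), an element reaches step 3 with probability at most $e^{-s}(1/D+e^{-g})=2/k$. So $S$ is taken with probability at most
$$x_S\big(\tau_S+22K_S/g+O(1)\big).$$
Use the first bound on $\tau_S$ in Lemma 8 if $K_S\le4g$, and the second otherwise. In both cases the probability is at most $x_S(L-g+O(1))$, as required.

An algorithm need not compute $z$. Let $c_S\ge0$ be the costs, let $x$ be optimal, and let $c(v)$ be the least cost of a set containing $v$. After step 1, solve the linear program
$$\min\ \sum_Sc_Sy_S+\sum_{v\in U_s}c(v)w_v\quad\text{subject to}\quad\sum_{S\ni v}y_S\ge g(1-w_v)\ \ (v\in U_s),$$
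with $y\ge0$ and $0\le w\le1$. One feasible solution is $y_S=2gx_Sz_S$, with $w_v$ the indicator of the event in (ii).

Using an optimal solution, take each $S$ independently with probability $\min\{1,y_S\}$. An element $v\in U_s$ is missed with probability at most $e^{-g(1-w_v)}\le w_v+1/D$. Cover each missed element by a cheapest set. Since $c(v)\le\sum_{S\ni v}x_Sc_S$, the same calculation bounds the expected total cost by $(L-g+O(1))\sum_Sc_Sx_S$. ∎

It remains to prove Proposition 9.

### 3.2. Independence polynomials

Consider a graph with vertex activities $\lambda_v\ge0$. Put $\lambda^A=\prod_{v\in A}\lambda_v$ and $I=\sum_A\lambda^A$, where $A$ ranges over the independent sets. Let $I_v$ be the corresponding sum after deleting the closed neighbourhood $N[v]$.

**Lemma 10.** For every $M\ge1$,
$$\sum_v\lambda_vI_v=\sum_A|A|\lambda^A\le I\ln I,\qquad\sum_A|A|(|A|-1)\lambda^A\le I(\ln I)^2,\tag{9}$$
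$$I\ln I\le\ln M\sum_v\lambda_vI_v+\frac IM\sum_v\lambda_v.\tag{10}$$

*Proof.* The first inequality is a weak form of [7, Proposition 2.2]; here is a direct proof. Choose $A$ with probability $\lambda^A/I$. Fix a vertex $v$ and put $q=\Pr(v\in A)$. Deleting $v$ leaves the sum $(1-q)I\ge I_v$. Conditioning on whether $v\in A$ and using induction on the number of vertices,
$$\mathbb E|A|\le q+\ln((1-q)I)\le\ln I.$$
Applying this also after deleting each $N[v]$ gives the second inequality in (9). For (10), Jensen's inequality gives
$$IM^{-\mathbb E|A|}\le\sum_A\lambda^AM^{-|A|}\le\exp\Big(\sum_v\lambda_v/M\Big).\qquad∎$$

### 3.3. Construction of the weights

For each element $f$ and set $T$, put
$$Z_f(t)=e^{t-s}\sum_{T\ni f}x_T|T\cap U_t|,\qquad\beta_T=\frac1{RW}\int_{t_0}^se^{t-s}|T\cap U_t|\,dt.$$
Say that $f$ *retires* when $\int_{t_0}^tZ_f$ reaches $RW$. Then
$$\mathbb E\beta_T\le D/R=g^{-2},\qquad\sum_{T\ni f}x_T\beta_T\ge1\ \text{ if $f$ retires by time $s$}.\tag{11}$$

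Put $\lambda_0=ge^{-W}$. Call $S$ *large* if $\lambda_0|S\cap U_{t_0}|>R$. For each set $S$ that is not large, form the graph on $S\cap U_{t_0}$ whose edges are the heavy pairs of distinct elements. We run the following process on this graph, writing $I(t)$ and $I_v(t)$ for its independence polynomials.

Every vertex $v$ starts *active* at time $t_0$. While it is active, its activity is $\lambda_v(t)=ge^{t-s}$. It stops being active at the first time $\sigma_v\ge t_0$ at which one of the following holds:

- (S1) $v$ is covered, in which case its activity is reset to $0$;
- (S2) $v$ retires;
- (S3) $I(t)\ge b^2I_v(t)$;
- (S4) $I(t)\ge B$;
- (S5) $t=s$.

At a ring, the resets in (S1) are made before the other conditions are tested. After $\sigma_v$ the activity of $v$ stays constant, even if $v$ is later covered. Put $I_0=I(t_0)$. Since $I_0\le e^R<B$ and all jumps are downward, we always have $1\le I_v\le I\le B$.

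Call $v$ *ordinary in $S$* if $S$ is not large and $\lambda_0|N[v]|\le1$. For $v\in S\cap U_{t_0}$, define
$$a_{S,v}(t)=\begin{cases}I_v(\min\{t,\sigma_v\})/I_v(t_0)&\text{if $v$ is ordinary in $S$},\\1&\text{otherwise.}\end{cases}$$
Finally, set
$$z_S=\beta_S+\max\{a_{S,v}(s):v\in S\cap U_s\text{ has not retired by time }s\},$$
where an empty maximum is $0$.

### 3.4. Proof of Proposition 9(i)

By Markov's inequality, $S$ is large with probability at most $gD/R=1/g$. Now condition on $j$ and the process up to $t_0$, and suppose that $S$ is not large.

At most $\lambda_0h_{t_0}|S\cap U_{t_0}|^2$ elements are not ordinary. Each survives to time $s$ with probability $\lambda_0/g$. So their expected contribution to the maximum is at most $h_{t_0}R^2/g$. By Lemma 8, this averages to at most $11K_S/g^2$.

For ordinary $v$, we have $I_0\le(1+\lambda_0)^{|N[v]|}I_v(t_0)\le3I_v(t_0)$. If $v$ survives and does not retire, it stops through (S3), (S4) or (S5). In the last case $\lambda_v(s)=g$, so $I_v(s)\le I(s)/g$. Hence the maximum over ordinary elements is at most
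$$\frac3{I_0}\left(\frac{\sup_tI(t)}{b^2}+B\,\mathbf 1_{\{I(s)=B\}}+\frac{I(s)}g\right).\tag{12}$$
We show that (12) has expectation $O(1/g)$.

Let $A$ be an independent set with $i$ active vertices. The monomial $\lambda^A$ grows at relative rate $i$. It is reset to zero at a rate between $i-\varepsilon\binom i2$ and $i$. By (9), both $I$ and $\lambda_vI_v$ therefore have relative drift at most $\varepsilon b^2$. They become supermartingales after multiplication by $e^{-\varepsilon b^2(t-t_0)}$, a factor lying in $[1/2,1]$.

It follows that $\mathbb EI(s)\le2I_0$ and $\Pr(\sup_tI(t)\ge a)\le2I_0/a$. As $I\le B$, integration gives $\mathbb E\sup_tI(t)\le3bI_0$. This handles the first and third terms of (12).

For the middle term, we first prove that every vertex $v$ satisfies
$$\mathbb E[\lambda_v(s)I(s)]\le10b^5\lambda_0I_0.\tag{13}$$
Write $\sigma=\sigma_v$ and suppose that $\sigma>t_0$. Just before $\sigma$, every active vertex $f$, including $v$, satisfies $I\le b^2I_f$. By (9), the active vertices then have total activity at most $b^3$.

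If no clock rings at time $\sigma$, then $I(\sigma)\le b^2I_v(\sigma)$. Suppose instead that $T$ rings. Let $Q_T$ be the sum of $\lambda^A$ over independent sets with $|A\cap T|\ge2$. Separate the independent sets according to whether they contain zero, one or several active vertices of $T$. This gives
$$I(\sigma)\le b^2I_v(\sigma-)\le b^2\big((1+b^3)I_v(\sigma)+Q_T(\sigma-)\big).$$
Thus in all cases, including $\sigma=t_0$,
$$\lambda_v(\sigma)I(\sigma)\le\lambda_0I_0+2b^5\lambda_v(\sigma)I_v(\sigma)+b^2\sum_{(t,T)}\lambda_v(t-)Q_T(t-),$$
where the sum runs over all rings in $(t_0,s]$.

By (9), $\sum_Tx_TQ_T\le\varepsilon b^2B$. Also $\lambda_v$ is a martingale. So the right side has expectation at most
$$\lambda_0I_0+4b^5\lambda_0I_0+\varepsilon Wb^4B\lambda_0\le5b^5\lambda_0I_0.$$
After $\sigma$ the activity $\lambda_v$ is constant, and the conditional expectation of $I(s)$ is at most $2I(\sigma)$. This proves (13).

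Apply (10) at time $s$ with $M=b^5$. Using (13) and $\lambda_0|S\cap U_{t_0}|\le R$,
$$bB\Pr(I(s)=B)\le\mathbb E[I(s)\ln I(s)]\le(10\ln b+10)RI_0.$$
Since $b=g^2R$ and $\ln b=O(g)$, the middle term of (12) has expectation $O(1/g)$. Together with (11), this proves (i).

### 3.5. Proof of Proposition 9(ii)

Condition on $j$, on the process up to $t_0$, and on $v\in U_s$. This switches off the clocks of the sets containing $v$ and leaves the other clocks unchanged. Put
$$Y(t)=\sum_{S\ni v}x_Sa_{S,v}(t),$$
so that $Y(t_0)=1$. If $v$ retires, (11) gives $\sum_{S\ni v}x_Sz_S\ge1$. Otherwise this sum is at least $Y(s)$. It suffices to bound $\Pr(Y(s)<1/2)$.

Every monomial has nonnegative drift. So $Y-1$ is the sum of a nondecreasing process and a martingale $\mathcal M$, both starting at zero. We bound the variance of $\mathcal M$.

Let $y(f)\le x(v,f)$ be the total weight of the non-large sets containing both $v$ and $f$. Put $m_f(t)=e^{t-s}\mathbf 1_{\{f\in U_t\}}$. The definition of a large set gives
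$$\sum_fy(f)m_f(t_0)\le R/g.\tag{14}$$
Let $P_t$ consist of the elements $f\in U_t$ that have not retired and satisfy $x(v,f)\le\varepsilon$.

Resetting $\lambda_f$ changes $I_v$ by at most $B\lambda_f$. It has no effect on $I_v$ if $(v,f)$ is heavy. So, in terms of the state just before the ring, a ring of $T$ changes $Y$ by at most
$$\Delta_T=Bg\,e^{t-s}\sum_{f\in T\cap P_t}y(f).$$
The last sum is at most $\varepsilon|T\cap U_t|$. Hence
$$\sum_Tx_T\Delta_T^2\le\varepsilon B^2g^2\sum_{f\in P_t}y(f)\,m_f(t)Z_f(t).$$

If $x(v,f)\le\varepsilon$, then $m_f$ is a submartingale with $\mathbb Em_f(s)\le e^{\varepsilon W}m_f(t_0)\le2m_f(t_0)$. The definition of retirement therefore gives
$$\mathbb E\int_{t_0}^sm_f(t)Z_f(t)\mathbf 1_{\{f\text{ not retired at }t\}}\,dt\le RW\,\mathbb Em_f(s)\le2RWm_f(t_0).$$
Combining these bounds with (14),
$$\mathbb E\mathcal M(s)^2\le\mathbb E\int_{t_0}^s\sum_Tx_T\Delta_T^2\,dt\le2\varepsilon WB^2gR^2=\frac{2gR^2}B.$$
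By Chebyshev's inequality, $\Pr(Y(s)<1/2)\le8gR^2/B\le1/D$. This proves Proposition 9 and Theorem 2. ∎

## 4. Open problems

Theorem 1 places $(\ln\delta-\delta c_\delta)/\ln\ln\delta$ between $10^{-6}$ and $2+o(1)$. Does this ratio converge, and is the limit $2$?

For general set systems, the saving over $\ln k$ in the worst-case integrality gap is now known to lie between $\Omega(\ln\ln\ln k)$ and $O(\ln\ln k)$. Its order remains open.
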